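# Finite-time blow-up for the Adkins–Nappi model and for real defocusing wave equations in dimensions four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove global regularity for the equivariant Adkins–Nappi model. Smooth finite-energy solutions blow up in every topological degree, and blow-up data are dense below the critical Sobolev regularity. We also prove blow-up from smooth, real, radial data for the defocusing quintic wave equation in dimension five and the defocusing septic equation in dimension four. More generally, every smooth imploding relativistic Euler profile yields real-valued blow-up. The main tool is a Carleman estimate that is insensitive to parametric resonance.

## 1. Introduction

### 1.1. The Adkins–Nappi model

The Skyrme and Adkins–Nappi [AN] models modify the wave map equation $\mathbb R^{1+3}\to\mathbb S^3$ in order to prevent collapse. The equivariant Adkins–Nappi equation is

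$$u_{tt}-u_{rr}-\frac2ru_r+\frac{\sin 2u}{r^2}+\frac{(u-\sin u\cos u)(1-\cos 2u)}{r^4}=0,\tag{1.1}$$

with conserved energy

$$\int_0^\infty\Big[\frac{u_t^2+u_r^2}2+\frac{\sin^2u}{r^2}+\frac{(u-\sin u\cos u)^2}{2r^4}\Big]r^2\,dr.$$

Geba, Nakanishi and Rajeev [GNR] state the prediction that smooth finite-energy solutions of both models are global. For the equivariant Skyrme model this was proved by Li [Li], and Jeong [J] has proved soliton resolution. For (1.1) the best results were the following.

- Energy does not concentrate (Geba–Rajeev [GR]).
- Solutions are global and scatter if the data for $u/r$ are small in $(\dot H^2\cap\dot H^1)\times H^1(\mathbb R^5)$ [GNR].
- Solutions whose critical norm stays bounded are global and scatter to a static solution (Lawrie [La], Lawrie–Rodriguez [LR]).

We show that the prediction is false for (1.1). For odd $p\ge3$ put

$$\alpha=\frac2{p-1},\qquad \ell=1+2\alpha,$$

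and fix a periodic function $\Phi$ with

$$\Phi''+\Phi^p=0,\qquad (1+\alpha)\Phi'^2+\alpha\Phi^{p+1}=1.\tag{1.2}$$

Call data $(u_0,u_1)$ *admissible* if they have finite energy and $u_0/r,\ u_1/r$ are smooth radial functions on $\mathbb R^5$.

**Theorem 1.** *There is $\beta\in(1,38/37)$ with the following property. Let $(u_0,u_1)$ be admissible, $1\le s<2$ and $\epsilon>0$. There are admissible data $(\tilde u_0,\tilde u_1)$, equal to $(u_0,u_1)$ for $r\ge\epsilon$, with*

$$\|r^{-1}(\tilde u_0-u_0,\tilde u_1-u_1)\|_{H^s\times H^{s-1}(\mathbb R^5)}<\epsilon,$$

*whose solution of (1.1) is smooth on an interval $[0,t_*)$, $t_*<\epsilon$, and satisfies*

$$u_r(t,0)=c_1(t_*-t)^{-\beta/2}\Big[\Phi\big(c_2(t_*-t)^{1-\beta}\big)+o(1)\Big]\qquad(t\uparrow t_*).$$

*Here $c_1,c_2>0$, and $p=5$ in (1.2).*

Thus blow-up occurs in every degree, and in degree zero it occurs with arbitrarily small energy. The regularity exponent $2$ in [GNR] is optimal, and the a priori bound in [La, LR] cannot be removed.

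### 1.2. Defocusing wave equations

At small scales, (1.1) is governed by the case $d=p=5$ of

$$v_{tt}-\Delta v+v^p=0,\qquad v:\mathbb R^{1+d}\to\mathbb R.\tag{1.3}$$

For *complex* solutions, blow-up was proved by Shao, Wei and Zhang [SWZ1, SWZ2] for $d=4$, $p\ge29$ and $d\ge5$, $p\ge17$, and by Buckmaster and Chen [BC] for $(d,p)=(4,7)$. For *real* solutions there are two recent results.

- Cadiot, Ionescu and Palasek [CIP] give a computer-assisted proof for $p=3$, $d\ge9$; for $p=5$, $d\ge7$; and for $p=7$, $d\ge6$.
- Shao, Wei and Zhang [SWZ3] prove blow-up assuming an Euler profile together with a quantitative condition on its radius of analyticity. They deduce blow-up for $d\ge4$ and all sufficiently large odd $p$.

As in [SWZ3, Assumption 1], a *profile for $(d,p)$* is a number $\beta>1$ and a smooth odd function $V:[-1,1]\to(-1,1)$ such that

$$Z\big[(1-ZV)^2-\ell(Z-V)^2\big]V'=(1-V^2)\big[\ell\beta Z(1-V^2)-(d-1)V(1-ZV)\big].\tag{1.4}$$

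We remove the analyticity condition, and we construct the profile needed for (1.1).

**Theorem 2.** *Let $d\ge4$ and let $p\ge3$ be odd. If a profile for $(d,p)$ exists, then (1.3) has a solution with real radial $C_c^\infty$ data that blows up in finite time.*

**Theorem 3.** *A profile for $(5,5)$ exists, with $1<\beta<38/37$.*

Profiles are known to exist for $(4,7)$ [BC], and for $d=4$, odd $p\ge29$ and $d=5$, odd $p\geq17$ [SWZ1, SWZ2]. Adding dummy variables and cutting off the data gives the following.

**Corollary 4.** *Equation (1.3) blows up from real $C_c^\infty$ data for $p=5$, $d\ge5$; for $p=7$, $d\ge4$; for odd $p\ge17$, $d\ge5$; and for odd $p\ge29$, $d\ge4$.*

The proofs of Theorems 1–3 use neither the cited profiles nor computer assistance. We make no claim about stability.

### 1.3. Method

Blow-up driven by an imploding fluid is due to Merle, Raphaël, Rodnianski and Szeftel [MRRS]. Its relativistic version, the use of expansions with logarithms, and the real ansatz $v\approx m^\alpha\Phi(\theta)$ come from [SWZ2, SWZ3]. Shooting between consecutive resonances, with Taylor polynomials as barriers, follows [MRRS, BCG, SWZ1, BC].

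The obstacle in the real case is parametric resonance. The linearized potential oscillates rapidly, so energy estimates lose a factor $\exp(CT^{1-\beta})$, where $T$ is the time remaining to blow-up.

We do not estimate the Cauchy problem. We need only *some* solution of the linearized equation, and by duality this requires an estimate only for compactly supported functions. We obtain it in Section 4 from a Morawetz-type multiplier tangent to the level sets of the phase. This multiplier commutes with the oscillating potential, and the resulting loss is polynomial.

Throughout, $\kappa=\beta-1$.

## 2. The profile

### 2.1. A general fact

Put $U=(Z-V)/(1-ZV)$, so that $\operatorname{artanh}U=\operatorname{artanh}Z-\operatorname{artanh}V$. Then (1.4) becomes

$$Z(1-Z^2)(1-\ell U^2)U'=(1-U^2)\big[Z(d-\ell\beta+\ell\kappa U^2)-(d-1)U\big].\tag{2.1}$$

**Lemma 2.1.** *For any profile, $U>0$ on $(0,1]$. The function $1-\ell U^2$ has exactly one zero $Z_s$ in $[0,1]$, and this zero is simple.*

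*Proof.* We have $U(0)=0$ and $U(1)=1$. If $d\le\ell\beta$, then $U'<0$ wherever $U$ is small and positive, which is impossible. So $d>\ell\beta$. Then $U'>0$ at every zero of $U$, including $U'(0)=1-\ell\beta/d$. Hence $U>0$.

Where $U=\ell^{-1/2}$, the bracket in (2.1) vanishes, and this determines $Z$. If $U'$ vanished there, differentiating (2.1) would give $d-\ell\beta+\kappa=0$, which is false. ∎

### 2.2. Reduction to an Abel equation

The rest of this section proves Theorem 3. Take $d=5$, $\ell=2$, and set

$$\xi=1-2U^2,\qquad N=3-\kappa-\kappa\xi-\frac{4U}Z.\tag{2.2}$$

Then (2.1) reads

$$\frac{dZ}{dU}=\frac{(1-Z^2)\,\xi}{(1-U^2)\,N}.\tag{2.3}$$

In terms of $N(\xi)$ this is

$$4(1-\xi^2)NN'+(2+3\xi)N^2-6[1-\kappa+(2-\kappa)\xi]N+\xi[(3-\kappa-\kappa\xi)^2-8(1-\xi)]=0.$$

With $\iota=\kappa/(1-\kappa)$ and $N=\frac32(1-\kappa)M$, it becomes

$$\mathcal F[M]:=(1-\xi^2)MM'+\tfrac14(2+3\xi)M^2-(1+(2+\iota)\xi)M+\xi q(\xi)=0,\tag{2.4}$$

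$$q=q_0+(1+\tfrac23\iota-q_0)\xi+\tfrac19\iota^2\xi^2,\qquad 9q_0=1-4\iota(1+\iota).$$

We use $\nu\in[7,8]$ as the parameter. Put $\mu=1/(\nu+1)\in[\frac19,\frac18]$ and define $\iota>0$ by $q_0=\mu(1-\mu)$. Then $\iota<1/36$, so $0<\kappa<1/37$.

The function $q$ is increasing on $[-1,1]$, and $q(-1)<0<q(-0.105)$. Let $\xi_*\in(-1,-0.105)$ be its zero.

We continue solutions of (2.4) to the left within $(-1,1)$, using two rules.

**(R1)** A solution continues until it tends to $0$, since $M'$ grows at most linearly for large $|M|$. It cannot tend to $0$ at a point where $\xi q>0$, since $(M^2)'<0$ near such a point.

**(R2)** If $\mathcal F[B]/B<0$, the inequality $M<B$ persists to the left. Indeed, at a contact point $(1-\xi^2)(B'-M')=\mathcal F[B]/B$.

### 2.3. Taylor coefficients at the sonic point

Let $P_j=\mu\xi+a_2\xi^2+\dots+a_j\xi^j$ be the truncations of the formal solution of (2.4). They are determined by

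$$\mathcal F[P_{j-1}]=r_j\xi^j+O(\xi^{j+1}),\qquad (1-(j+1)\mu)a_j=r_j.$$

A term $s_k\xi^k$ of $M^2$ contributes

$$s_k\xi^{k-1}\big[\tfrac k2+\tfrac12\xi-(\tfrac k2-\tfrac34)\xi^2\big]\tag{2.5}$$

to $\mathcal F[M]$. This gives

$$a_2=1+\frac{\frac32\mu^2+\iota(\frac23-\mu)}{1-3\mu}\in[1.02,1.07],$$

$$\tau:=2a_2+\mu-2-\iota=\mu+\frac{3\mu^2+\iota(\frac13+\mu)}{1-3\mu}\in[0.166,0.23],$$

and

$$\begin{aligned}
r_3&=\tau a_2-\tfrac14\mu^2+\tfrac19\iota^2,\\
r_4&=(\tau+3a_2)a_3+\tfrac12a_2(a_2-3\mu),\\
r_5&=(\tau+4a_2)a_4+\big\{3a_3^2+(a_2-\tfrac52\mu)a_3-\tfrac54a_2^2\big\},\\
r_6&=(\tau+5a_2)a_5+\big\{(7a_3+a_2-\tfrac72\mu)a_4+\tfrac12a_3^2-\tfrac72a_2a_3\big\},\\
r_7&=(\tau+6a_2)a_6+\big\{(8a_3+a_2-\tfrac92\mu)a_5+(4a_4+a_3-\tfrac92a_2)a_4-\tfrac94a_3^2\big\}.
\end{aligned}$$

Substituting the bounds successively gives the following table.

| $j$ | $(1-(j+1)\mu)^{-1}$ | term in braces | $a_j$ |
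|---|---|---|---|
| 3 | $[9/5,\,2]$ | | $[0.29,\,0.5]$ |
| 4 | $[9/4,\,8/3]$ | | $[2.8,\,5.7]$ |
| 5 | $[3,\,4]$ | $[-1,0]$ | $[32,\,103]$ |
| 6 | $[9/2,\,8]$ | $[0,27]$ | $[750,\,4900]$ |
| 7 (for $\nu>7$) | $\ge9$ | $\ge0$ | $\ge56a_6\ge42000$ |

For $\nu\in(7,8]$ define $h>0$ by $a_7h^5=\frac12$, and put $t_j=a_jh^{j-2}$. Then

$$h<0.105,\quad t_3\le0.053,\quad t_4\le0.063,\quad t_5\le0.12,\quad t_6\le0.13.$$

The last bound follows from $t_6^5=a_6^5/(2a_7)^4\le4900/112^4$.

**Lemma 2.2.** *For $\nu\in(7,8]$ we have $\mathcal F[P_7]\ge a_7\xi^8$ on $[-h,0]$. In particular $r_8>0$.*

*Proof.* Only monomials of degree at least $8$ survive in $\mathcal F[P_7]$. Divide them by $a_7\xi^8$. By (2.5), their contributions have these lower bounds.

| source | lower bound |
|---|---|
| $a_2a_7$ | $a_2(9-h-7.5h^2)\ge8.98$ |
| $a_3a_7,\ a_5a_7$ | $-10t_3-12t_5\ge-1.97$ |
| $a_7^2$ | $-3.5$ |
| the term linear in $M$ | $-2.03$ |
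| $\mu a_6,\ a_2a_5,\ a_3a_4$ | $-5.5(\mu a_6+a_2a_5+a_3a_4)/a_7\ge-0.03$ |
| $a_4a_6,\ a_5^2$ | $-5h(2a_4a_6+a_5^2)/a_7\ge-0.24$ |
| $a_6^2$ | $-12t_6^2\ge-0.21$ |

The remaining contributions have $k\in\{8,9,11,13\}$ in (2.5) and are nonnegative. For $k=8$ this uses that the monomial of degree $7$ has been removed. The listed bounds add up to $1$. ∎

### 2.4. The region $\xi<0$

Writing $M=\xi z$ in (2.4) gives, for bounded $z$,

$$(1-\xi^2)z\,\xi z'=(z-\mu)(1-\mu-z)+O(\xi).\tag{2.6}$$

At $z=\mu$ this is a Briot–Bouquet equation with exponent $\nu-1$. Hence, for $\nu\in(7,8)$, there is an analytic solution $M_1=P_7+a_8\xi^8+\cdots$ near $0$.

**Lemma 2.3.** *For $\nu\in(7,8)$, $M_1$ extends to a negative solution on $(-1,0)$.*

*Proof.* Let $B=\mu\xi+\frac45\xi^2$. Then

$$\mathcal F[B]=(1-3\mu)(a_2-\tfrac45)\xi^2+\big[\tfrac45(\mu-\tfrac25-\iota)-\tfrac{\mu^2}4+\tfrac{\iota^2}9\big]\xi^3+\tfrac25(\tfrac45-3\mu)\xi^4-\tfrac45\xi^5,$$

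and every term is positive for $\xi<0$.

If a smooth function vanishes at a point of $[\xi_*,0)$, then its image under $\mathcal F$ equals $\xi q\le0$ there. So $B<0$ on $[\xi_*,0)$ and, by Lemma 2.2, $P_7<0$ on $[-h,0)$.

Since $a_8=r_8/(1-9\mu)<0$, we have $M_1<P_7$ just to the left of $0$. By (R1) and (R2) this holds on $[-h,0)$. Moreover

$$P_7(-h)\le-\mu h+h^2(a_2+t_4+t_6-\tfrac12)<B(-h).$$

Hence $M_1<B<0$ on $[\xi_*,-h]$. On $(-1,\xi_*)$ we have $\xi q>0$, and (R1) applies. ∎

### 2.5. Shooting from the center

The graphs of solutions of (2.4) are orbits of

$$\dot\xi=(1-\xi^2)M,\qquad \dot M=-\tfrac14(2+3\xi)M^2+(1+(2+\iota)\xi)M-\xi q.$$

The point $(1,\frac2{15}(3+\iota))$ is a saddle, with unstable manifold in the line $\xi=1$. Its stable manifold is the graph of an analytic solution $M_0$, which depends continuously on $\nu$. We have $M_0(1)<\frac12$ and

$$\mathcal F[\xi/2]=\xi\big[q_0-\tfrac14+(\tfrac18+\tfrac\iota6-q_0)\xi+(\tfrac{\iota^2}9-\tfrac1{16})\xi^2\big]<0\quad\text{on }(0,1].$$

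By (R1) and (R2), $M_0$ exists on $(0,1]$ and $0<M_0<\xi/2$.

For $z=M_0/\xi$, equation (2.6) has the form

$$\xi z'=k(\xi)\big(z-\mu+O(\xi)\big),\qquad k=\frac{1-\mu-z}{(1-\xi^2)z}\ge\frac34.$$

Comparison with $\mu\pm C\xi^{1/2}$ shows that $z\to\mu$ as $\xi\downarrow0$. Then $k>2$ near $0$, and comparison with $\mu\pm C\xi$ gives $M_0=\mu\xi+O(\xi^2)$, uniformly for $\nu\in[7,8]$.

Let $R_j=M_0-P_j$. Subtracting $\mathcal F[P_j]$ from $\mathcal F[M_0]=0$ gives, on $(0,\frac12]$,

$$\xi R_j'=(\nu+O(\xi))R_j-\xi^{j+1}\big(r_{j+1}/\mu+O(\xi)\big).$$

With an integrating factor $e_j=1+O(\xi)$, this becomes

$$(\xi^{-\nu}e_jR_j)'=-\xi^{j-\nu}\big(r_{j+1}/\mu+O(\xi)\big).\tag{2.7}$$

The error terms are continuous in $\nu$. They are uniform on $[7,8]$ if $j=6$, and on compact subsets of $(7,8]$ if $j=7$.

Taking $j=7$, we see that $C(\nu)=\lim_{\xi\downarrow0}\xi^{-\nu}R_7$ exists and is continuous on $(7,8)$, and that

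$$C(\nu)=\frac{r_8}{\mu(8-\nu)}+O(1)\to+\infty\qquad(\nu\uparrow8).$$

Now take $j=6$ and $7<\nu\le7.5$. Since $a_7=r_7/(\mu(\nu-7))$, integrating (2.7) gives

$$\xi^{-\nu}e_6R_6=a_7(\xi^{7-\nu}-2^{\nu-7})+O(1).$$

As $R_6=R_7+a_7\xi^7$, we obtain $C(\nu)=-2^{\nu-7}a_7+O(1)\to-\infty$ as $\nu\downarrow7$.

Fix $\nu\in(7,8)$ with $C(\nu)=0$. Then $R=M_0-M_1$ is $o(\xi^\nu)$ and solves $\xi R'=(\nu+O(\xi))R$, so $R=0$. We have found an analytic solution $M$ on $(-1,1]$ with $M/\xi>0$.

### 2.6. End of the proof of Theorem 3

Put $U=\sqrt{(1-\xi)/2}$ and $N=\frac32(1-\kappa)M$. The function $N_c=3-\kappa-\kappa\xi-4U$ corresponds to $Z\equiv1$. It solves the same equation as $N$ and has the sign of $q$. Thus $N<N_c$ on $[\xi_*,0]$ by comparing signs, and on the rest of $(-1,1)$ by ODE uniqueness.

Therefore (2.2) defines $Z(U)\in(0,1)$ for $0<U<1$, and $Z$ solves (2.3). Near $U=0$ it is odd and analytic, with derivative $5/(3-2\kappa)$. Since $\xi/N$ is positive and analytic, $dZ/dU>0$ everywhere.

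As $U\to1$, $Z$ tends to some $Z_1\le1$, and $N\to3-4/Z_1<0$. So

$$\frac{d\operatorname{artanh}Z}{d\operatorname{artanh}U}=\frac\xi N$$

has a positive limit, which forces $Z_1=1$. Then $\xi/N-1=O((1-U)+(1-Z))$ decays exponentially in $\operatorname{artanh}U$. Hence $\operatorname{artanh}V:=\operatorname{artanh}Z-\operatorname{artanh}U$ has a finite limit.

Thus $V$ is an odd analytic solution of (1.4) on $(-1,1)$ with $\sup|V|<1$. Equation (1.4) is regular at $Z=\pm1$ when $|V|<1$, so $V$ extends smoothly. ∎

## 3. The approximate solution

Fix $d\ge4$, odd $p\ge3$, and a profile. Extend $V$ by (1.4) to $[0,R]$, for some $R>1$ such that $|V|<1$, $ZV<1$ and $\ell U^2>1$ on $[1,R]$.

Write $T>0$ for the time to blow-up, and set $y=x/T$, $Z=|y|$, $r=|x|$ and $\Box=\partial^a\partial_a=\partial_T^2-\Delta$. We solve

$$\Box v+f(x,v)=0.\tag{3.1}$$

For Theorem 2 we take $f=v^p$. For Theorem 1 we take $d=p=5$, the profile of Theorem 3, and

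$$f=v^5+\eta v^3k_1(\eta r^2v^2)+\eta r^2v^7k_2(\eta r^2v^2),\qquad0\le\eta\le1,\tag{3.2}$$

where $k_1,k_2$ are fixed smooth functions. All estimates will be uniform in $\eta$.

For a phase $\theta$ with timelike gradient, put

$$m=(\theta_T^2-|\nabla\theta|^2)^{1/2},\qquad\mathcal E(\theta)=\partial_a(m^{2\alpha}\partial^a\theta),\qquad D=m^{-2}\partial^a\theta\,\partial_a.$$

Define $\theta_0=T^{-\kappa}\Theta(Z)$ by $\Theta(0)=1$ and $\Theta'/\Theta=\kappa V/(1-ZV)$. With $H=\kappa\Theta/(1-ZV)$,

$$\partial_T\theta_0=-T^{-\beta}H,\qquad\partial_r\theta_0=T^{-\beta}HV,\qquad m_0=T^{-\beta}H\sqrt{1-V^2}.$$

The equation $\mathcal E(\theta_0)=0$ reads

$$-\ell\beta+(V-Z)\big(\log[H^\ell(1-V^2)^\alpha]\big)'+V'+(d-1)V/Z=0,$$

which is (1.4). Sections 3–5 prove the following.

**Proposition 3.1.** *There are $T_0>0$, $R_0>1$ and a smooth real radial solution of (3.1) on $\{0<T\le T_0,\ r\le R_0T\}$ with*

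$$v=m_0^\alpha\big(\Phi(\theta_0)+o(1)\big)\qquad(T\to0).$$

*The numbers $T_0,R_0$ and the $C^k$ bounds on the Cauchy data at $T_0$ are independent of $\eta$.*

### 3.1. The acoustic operator

The linearization of $\mathcal E$ at $\theta_0$ is

$$\mathcal P\varphi=\partial_a(G^{ab}\partial_b\varphi)=\partial_a\big[m_0^{2\alpha}\big(\partial^a\varphi+2\alpha m_0^{-2}\partial^a\theta_0\,\partial^b\theta_0\,\partial_b\varphi\big)\big].$$

The form $G$ is Lorentzian and $G(dT,dT)>0$. Its radial characteristic speeds are $(V\pm\ell^{-1/2})/(1\pm V\ell^{-1/2})$. The larger speed equals $Z_s$ at $Z=Z_s$.

**Lemma 3.2.** *Let $\gamma_0\in\mathbb R$, let $j\ge0$ be an integer, and let $h(y)$ be smooth and radial on $|y|\le R$. There is a finite sum $\varphi=T^{\gamma_0}\sum_i(\log T)^i\varphi_i(y)$, with smooth radial coefficients, such that*

$$\mathcal P\varphi=T^{\gamma_0-2-2\alpha\beta}(\log T)^jh.$$

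*Proof.* Write $\mathcal P(T^\gamma\phi(Z))=T^{\gamma-2-2\alpha\beta}P(\gamma)\phi$. The ordinary differential operator $P(\gamma)$ is polynomial in $\gamma$. Its leading coefficient is a nonvanishing multiple of $G(dZ,dZ)$, hence of $1-\ell U^2$. By Lemma 2.1 its only singular points are $0$ and $Z_s$.

Near $y=0$, $P(\gamma)$ is elliptic with smooth coefficients in $y$. So $P(\gamma)\phi=h$ has a unique smooth radial solution on $[0,Z_s)$ with prescribed $\phi(0)$. This solution is given by a Volterra equation and is entire in $\gamma$.

The point $Z_s$ is a regular singular point, with exponents $0$ and $n(\gamma)$. The function $n$ is affine. It is nonconstant because $G(dT,dZ)\ne0$ there, a timelike covector never being orthogonal to a null one. For $n(\gamma)\notin\{1,2,\dots\}$, the Frobenius method gives a unique smooth solution on $(0,R]$ with prescribed $\phi(Z_s)$. It is the sum of a Taylor polynomial of high degree, with coefficients rational in $\gamma$, and the solution of a Volterra equation. So it is meromorphic in $\gamma$.

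Matching the two solutions at $Z_s/2$ is a $2\times2$ linear system with meromorphic coefficients. Away from the exceptional $\gamma$, its determinant vanishes only if $P(\gamma)$ has a nonzero smooth null solution $\phi$.

In that case $T^\gamma\phi$ solves $\mathcal P\varphi=0$ in $\{r\le Z_sT\}$. No energy enters this characteristic cone as $T$ decreases. By homogeneity of $G$ and Gronwall's inequality, the energy is $O(T^{-C})$ as $T\to0$, with $C$ independent of $\gamma$. This is impossible for very negative real $\gamma$. So the determinant is not identically zero.

We obtain a meromorphic family $\phi_\gamma$ of smooth solutions of $P(\gamma)\phi_\gamma=h$. Take

$$\varphi=\operatorname{Res}_{\gamma=\gamma_0}\ j!\,(\gamma-\gamma_0)^{-j-1}T^\gamma\phi_\gamma.\qquad∎$$

### 3.2. Expansion to all orders

Let $\mathcal S^\gamma$ be the space of formal series

$$\sum_{\gamma'\ge\gamma}\sum_jT^{\gamma'}(\log T)^jc_{\gamma',j}(y,\sigma),$$

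with finitely many terms below any given exponent. The coefficients are real and smooth, radial in $|y|\le R$, periodic in $\sigma$ with the period of $\Phi$, and polynomial in $\eta$.

We look for $a,g\in\mathcal S^{2\kappa}$, with $a$ independent of $\sigma$, and set

$$\theta=\theta_0(1+a),\qquad \tilde v=m^\alpha(\Phi(\sigma)+g),\qquad v_{\rm a}=\tilde v|_{\sigma=\theta}.$$

Since $\alpha p=\alpha+2$, the chain rule gives

$$m^{-\alpha-2}\big(\Box v_{\rm a}+f(x,v_{\rm a})\big)=\big[L_0g+\Gamma\Phi'+\mathcal R(a,g)\big]_{\sigma=\theta}.$$

Here $L_0=\partial_\sigma^2+p\Phi^{p-1}$, $\Gamma=m^{-2\alpha-2}\mathcal E(\theta)$, and

$$\mathcal R=(2D+\Gamma)g_\sigma+\big[(\Phi+g)^p-\Phi^p-p\Phi^{p-1}g\big]+m^{-\alpha-2}\big[\Box\tilde v+f(x,\tilde v)-\tilde v^p\big],$$

where $D$ and $\Box$ act at fixed $\sigma$.

Write $\Gamma=\Gamma_1a+\Gamma_2(a)$, where $\Gamma_1a=m_0^{-2\alpha-2}\mathcal P(\theta_0a)$ and $\Gamma_2$ is at least quadratic. By Lemma 3.2 we can fix a termwise linear right inverse $\Gamma_1^{-1}$. It lowers exponents by $\kappa$.

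The solutions of $L_0g=0$ are spanned by $\Phi'$ and the nonperiodic function $\alpha\Phi+\sigma\Phi'$. So $L_0$ is invertible on periodic functions orthogonal to $\Phi'$. Decompose $\mathcal R=\mathcal R^\parallel\Phi'+\mathcal R^\perp$ accordingly. It suffices to solve

$$a=-\Gamma_1^{-1}\big(\Gamma_2(a)+\mathcal R^\parallel\big),\qquad g=-L_0^{-1}\mathcal R^\perp.\tag{3.3}$$

The operator $D$ raises exponents by $\kappa$, and $m^{-\alpha-2}\Box\,m^\alpha$ raises them by $2\kappa$. The extra terms in (3.2) contribute to $\mathcal R$ at order at least $\min(\beta,2-\beta)\ge3\kappa$. Therefore

$$\mathcal R=m_0^{-\alpha-2}(\Box m_0^\alpha)\,\Phi\quad\text{modulo }\mathcal S^{3\kappa}.\tag{3.4}$$

Since $\Phi\perp\Phi'$, the right side of (3.3) maps $\mathcal S^{2\kappa}\times\mathcal S^{2\kappa}$ to itself.

Changing $(a,g)$ by an element of $\mathcal S^\gamma\times\mathcal S^{\gamma+\kappa/2}$ changes $\mathcal R$ and $\Gamma_2$ by elements of $\mathcal S^{\gamma+3\kappa/2}$. So the image changes by an element of $\mathcal S^{\gamma+\kappa/2}\times\mathcal S^{\gamma+\kappa}$. Iteration therefore converges to a formal solution. By (3.4), the leading term of $g$ contains no logarithm.

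By Borel's lemma, choose smooth functions $a,g$ with these expansions. The expansions can be taken uniform in $\eta$ and differentiable term by term under $T\partial_T$, $\partial_y$, $\partial_\sigma$. For small $T$ and $|y|\le R$ we obtain

$$\mathrm{Res}:=\Box v_{\rm a}+f(x,v_{\rm a})=O(T^\infty)\quad\text{with all derivatives},\tag{3.5}$$

$$Q:=\partial_vf(x,v_{\rm a})=m^2\big(p\Phi(\theta)^{p-1}+O(\theta^{-2})\big).\tag{3.6}$$

Moreover $\theta-\theta_0\to0$ and $m/m_0\to1$. Each derivative of $v_{\rm a}$ or $Q$ is bounded by a power of $1/T$.

### 3.3. A slowly growing exponent

Let $e(s)$ be the $C^d$ norm of $\mathrm{Res}(T,\cdot)$ at $T=e^{-s/\kappa}$. Choose $s_j\ge j$, with $s_{j+1}\ge s_j+1$, such that $e(s)\le e^{-2js}$ for $s\ge s_j$ and all $\eta$. Let $\zeta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set

$$\lambda(s)=\sum_{j\ge1}\zeta(s-s_j),\qquad\Lambda(s)=\int_0^s\lambda.$$

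Then $\lambda\uparrow\infty$, $\lambda(s)\le s$, and every derivative of $\lambda$ is bounded. Since $\Lambda\le js$ on $[s_j,s_{j+1}]$,

$$e(s)\le C_je^{-js-\Lambda(s)}\quad\text{for every }j.\tag{3.7}$$

## 4. The Carleman estimate

Fix $R_1\in(1,R)$ and let $\mathcal C=\{0<T<T_0,\ r<R_1T\}$.

**Proposition 4.1.** *There are $\delta\in(0,1)$ and $n,n_0,C>0$ with the following property. Put*

$$\omega(T)=T^n\exp\big(-\tfrac\delta2\Lambda(\kappa\log\tfrac1T)\big).$$

*For all small $T_0$ and all radial $\varphi\in C_c^\infty(\mathcal C)$,*

$$\|\omega\varphi\|_{L^2_TH^1_x}\le C\|T^{-n_0}\omega\,(\Box+Q)\varphi\|_{L^2_{T,x}}.$$

### 4.1. Normal form

Put $s=\log\theta$ and $\varepsilon=1/\theta$. For small $T$, the pair $(s,Z)$ is a coordinate system. Consider the metric $m^2(dT^2-dr^2)$. In this metric $d\theta$ has unit length and $D$ is the gradient of $\theta$. After division by $\theta^2$, its coefficients in $(s,Z)$ converge with all derivatives, as $s\to\infty$, to functions of $Z$.

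Let $\theta\rho$ be arclength from the axis along the level curves of $\theta$. Then $\rho(s,Z)$ is odd in $Z$ and converges smoothly to a function $\rho_0(Z)$ with $\rho_0'>0$. Fix $\rho_*$ between $\rho_0(R_1)$ and $\rho_0(R)$. We work in $0\le\rho\le\rho_*$, which contains $\mathcal C$ for small $T_0$.

In the coordinates $(\theta,\rho)$ the inverse metric is $D\otimes D-\varepsilon^2\partial_\rho\otimes\partial_\rho$, the area element is $\theta\,d\theta\,d\rho$, and

$$D=\partial_\theta+\varepsilon b\,\partial_\rho.$$

The function $b(s,\rho)$ is odd in $\rho$, has bounded derivatives, and converges smoothly to some $b_0(\rho)$. For the phase $\theta_0$, the quantity $DZ$ is a positive multiple of $Z-V$. So Lemma 2.1 gives $b_0\ge0$.

Let

$$\mathcal D=D+\tfrac12\varepsilon b_\rho,\qquad K=-\partial_\rho^2+c_d\rho^{-2},\qquad c_d=\tfrac14(d-1)(d-3)>0.$$

The operator $\mathcal D$ is antisymmetric for $d\theta\,d\rho$. Conformal invariance in two dimensions gives

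$$m^{-2}(\partial_T^2-\partial_r^2)=(D+\varepsilon+\varepsilon b_\rho)D-\varepsilon^2\partial_\rho^2=\theta^{-1/2}\big(\mathcal D^2-\varepsilon^2\partial_\rho^2+O(\varepsilon^2)\big)\theta^{1/2},$$

where $O(\varepsilon^2)$ denotes a function. Also $mr=\theta\rho(1+O(\rho^2))$. Set $\psi=\theta^{1/2}r^{(d-1)/2}\varphi$. By (3.6),

$$m^{-2}\theta^{1/2}r^{(d-1)/2}(\Box+Q)\varphi=F+O(\varepsilon^2)\psi,\tag{4.1}$$

where

$$F=G+\varepsilon^2K\psi,\qquad G=\mathcal D^2\psi+p\Phi^{p-1}\psi,\qquad\Phi=\Phi(\theta).$$

All integrals below are with respect to $d\theta\,d\rho$. The function $\psi$ is $\rho^{(d-1)/2}$ times a smooth compactly supported function, and $d\ge4$. So no boundary terms arise.

### 4.2. The weight

Fix $N\geq1$, depending only on $d$, so large that for some $c>0$

$$\tfrac1{20}z^2\cosh z+c_d\Big(\tfrac N{10}+\tfrac{\sinh z}z-\tfrac9{10}\cosh z\Big)\ge c(1+z^2)(N+\cosh z)\qquad(z>0).\tag{4.2}$$

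Let $\delta>0$ be small. In the rest of this section, $c$ and $C$ are independent of $\delta$. The symbol $o(1)$ denotes quantities that tend to zero as $T_0\to0$ with $\delta$ fixed. In particular $\lambda^{-1}$ and $\varepsilon\lambda^j$ are $o(1)$.

Define

$$\phi(\rho)=\int_0^\rho\frac{\delta}{\sqrt{\delta^2+b_0^2}},\qquad z=\lambda(s)\phi(\rho),\qquad k=\lambda\phi',$$

$$A=e^{-\delta\Lambda}(Nz+\sinh z),\qquad w=A_\rho=e^{-\delta\Lambda}k(N+\cosh z).$$

Then $c_\delta\lambda\le k\le\lambda$ and $0\le A\le Cw/k$. Let $\mathcal L=D-\varepsilon b_\rho$.

Each derivative in $s$ or $\rho$ costs at most a factor $C_\delta\lambda$, and $\mathcal L^iA$ is odd in $\rho$. Hence, for $i,j\le3$,

$$|\partial_\rho^j\mathcal L^iA|\le C_\delta\varepsilon^i\lambda^{i+j-1}w,\qquad|\mathcal L^iA|\le C_\delta\rho\,\varepsilon^i\lambda^iw.\tag{4.3}$$

The function $\phi$ is chosen to give the sharper bounds

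$$|\mathcal LA|\le C\delta\varepsilon w,\qquad|Dw|+|\partial_\rho\mathcal LA|\le C\delta\varepsilon kw.\tag{4.4}$$

To prove them, compute

$$\theta\mathcal LA=e^{-\delta\Lambda}\lambda\big[(b_0\phi'-\delta)(N+\cosh z)+\delta(N+e^{-z}-Nz)\big]+o(1)w,$$

$$\theta Dw=e^{-\delta\Lambda}\lambda k\big[(b_0\phi'-\delta)\sinh z-\delta(N+e^{-z})\big]+o(1)kw,$$

and $\partial_\rho\mathcal LA=Dw-\varepsilon b_{\rho\rho}A$. Since $b_0\ge0$, we have $|b_0\phi'-\delta|\le\delta\phi'$. For large $\lambda$ we also have $1/\phi'\le1+C_\delta\rho\le1+z$, so that $1+z\le C\phi'\cosh z$. This proves (4.4).

Since $\phi$ is odd,

$$\rho^{-2}=k^2z^{-2}+O_\delta(1),\qquad A/\rho=e^{-\delta\Lambda}k\big(N+\tfrac{\sinh z}{z}\big)\big(1+O_\delta(\rho^2)\big).$$

Also $w_{\rho\rho}=e^{-\delta\Lambda}k^3\cosh z+O_\delta(\lambda w)$. So (4.2) gives

$$\tfrac1{20}w_{\rho\rho}+\frac{c_d}{\rho^2}\Big(\frac A\rho-\frac9{10}w\Big)\ge c\,w\,(k^2+\rho^{-2}).\tag{4.5}$$

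### 4.3. Three multipliers

Define

$$J=\Phi'\mathcal D\psi-\Phi''\psi,$$

$$\Sigma=\int w\big[J^2+\varepsilon^2\big(\psi_\rho^2+\rho^{-2}\psi^2+k^2\psi^2\big)\big],\qquad\mathfrak F=\int\frac{wF^2}{\varepsilon^2k^2}.$$

Write $\mathrm{Err}$ for any quantity bounded in absolute value by $(C\delta+o(1))\Sigma+C_\delta\mathfrak F$.

**Step 1: the time derivative.** Multiply $G=F-\varepsilon^2K\psi$ by $\tilde w\psi$, where $\tilde w=\varepsilon^2k^2w$, and integrate by parts:

$$\int\tilde w(\mathcal D\psi)^2=\int\tilde w\,p\Phi^{p-1}\psi^2-\int(D\tilde w)\psi\,\mathcal D\psi+\int\tilde w\psi(\varepsilon^2K\psi-F).$$

We have $D\tilde w=o(1)\tilde w$, and the last integral is $o(1)(\Sigma+\mathfrak F)$. Therefore

$$\int\varepsilon^2k^2w(\mathcal D\psi)^2\le C(\Sigma+\mathfrak F).\tag{4.6}$$

**Step 2: the Morawetz multiplier.** For $B$ odd in $\rho$, put $\mathcal M_B=B\partial_\rho+\frac12B_\rho$. This operator is antisymmetric on each level set of $\theta$ and commutes with functions of $\theta$. It satisfies $[\mathcal D,\mathcal M_B]=\mathcal M_{\mathcal LB}$. Hence

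$$\int G\,\mathcal M_B\psi=-\int\mathcal D\psi\;\mathcal M_{\mathcal LB}\psi,\tag{4.7}$$

$$\int\varepsilon^2K\psi\;\mathcal M_B\psi=\int\varepsilon^2\Big[B_\rho\psi_\rho^2-\tfrac14B_{\rho\rho\rho}\psi^2+c_d\frac B{\rho^3}\psi^2\Big].\tag{4.8}$$

The oscillating potential has disappeared from (4.7). However, for $B=A$ the right side of (4.7) is too large to be controlled by (4.6). We modify $A$ so that $J$ appears there in place of $\mathcal D\psi$.

Let $\bar c$ be the mean of $\Phi'^2$, and let $h(\theta)$ be a periodic function with $1+h'=\Phi'^2/\bar c$. Take

$$B=A+h\mathcal LA+\tfrac12h^2\mathcal L^2A.$$

Then

$$\mathcal LB=\Phi'^2B_1+\tfrac12h^2\mathcal L^3A,\qquad B_1=(\mathcal LA+h\mathcal L^2A)/\bar c.$$

By (4.3) and (4.6), the term $\mathcal L^3A$ contributes $o(1)(\Sigma+\mathfrak F)$ to (4.7). Antisymmetry gives $\int\Phi'\Phi''\psi\,\mathcal M_{B_1}\psi=0$. So, by (4.3) and (4.4),

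$$\Big|\int\Phi'^2\mathcal D\psi\,\mathcal M_{B_1}\psi\Big|=\Big|\int\Phi'J\,\mathcal M_{B_1}\psi\Big|\le C\delta\int w|J|\,\varepsilon(|\psi_\rho|+k|\psi|)\le C\delta\Sigma.$$

Next, $|\mathcal M_B\psi|\le Cw(|\psi_\rho|/k+|\psi|)$ gives

$$\Big|\int F\mathcal M_B\psi\Big|\le C(\mathfrak F\Sigma)^{1/2}=\mathrm{Err}.$$

Finally, by (4.3), replacing $B$ by $A$ on the right of (4.8) costs $o(1)\Sigma$. Adding (4.7) and (4.8), we conclude that

$$\int\varepsilon^2\Big[w\psi_\rho^2-\tfrac14w_{\rho\rho}\psi^2+c_d\frac A{\rho^3}\psi^2\Big]=\mathrm{Err}.\tag{4.9}$$

**Step 3: control of $J$.** Put $I=(1+\alpha)\Phi'\psi-\alpha\Phi\mathcal D\psi$. From (1.2) and $\alpha p=\alpha+2$,

$$\psi=\Phi'I+\alpha\Phi J,\qquad\mathcal DJ=\Phi'G,\qquad\mathcal DI=J-\alpha\Phi G.$$

Consequently $(D+\varepsilon b_\rho)(IJ)=J^2+G\tilde\psi$, where

$$\tilde\psi=\psi-2\alpha\Phi J=(1-2\alpha\Phi^{p+1})\psi-2\alpha\Phi\Phi'\mathcal D\psi.\tag{4.10}$$

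Multiply by $w$ and integrate. Both $|I|$ and $|\tilde\psi|$ are at most $C(|\psi|+|\mathcal D\psi|)$. By (4.4) and (4.6), the integrals $\int(Dw)IJ$ and $\int wF\tilde\psi$ are therefore $\mathrm{Err}$. So

$$\int wJ^2=\int\varepsilon^2w\Big(\psi_\rho\tilde\psi_\rho+\frac{c_d}{\rho^2}\psi\tilde\psi\Big)+\int\varepsilon^2w_\rho\psi_\rho\tilde\psi+\mathrm{Err}.\tag{4.11}$$

By the first formula in (4.10), the last integral is

$$-\tfrac12\int\varepsilon^2w_{\rho\rho}\psi^2+O_\delta(\varepsilon_*)\Sigma,\qquad\varepsilon_*=\sup\varepsilon\lambda=o(1).$$

For the other integral use the second formula in (4.10). Put $\mathfrak q=\psi_\rho^2+c_d\rho^{-2}\psi^2$. Since $b=O(\rho)$,

$$\psi_\rho(\mathcal D\psi)_\rho+c_d\rho^{-2}\psi\,\mathcal D\psi=\tfrac12D\mathfrak q+O(\varepsilon)\mathfrak q.$$

After an integration by parts along $D$, the first integral on the right of (4.11) becomes

$$\int\varepsilon^2w\big[1-2\alpha\Phi^{p+1}+\alpha(\Phi\Phi')'\big]\mathfrak q+o(1)\Sigma.$$

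By (1.2) and $\alpha\le1$, the bracket equals

$$1+\alpha\Phi'^2-3\alpha\Phi^{p+1}\le1+\frac\alpha{1+\alpha}\le\frac32.$$

Hence

$$\int wJ^2+\tfrac12\int\varepsilon^2w_{\rho\rho}\psi^2-\tfrac32\int\varepsilon^2w\,\mathfrak q\le\mathrm{Err}.\tag{4.12}$$

### 4.4. Proof of Proposition 4.1

Add $\frac35$ times (4.12) to (4.9):

$$\int\Big\{\tfrac35wJ^2+\tfrac1{10}\varepsilon^2w\psi_\rho^2+\varepsilon^2\Big[\tfrac1{20}w_{\rho\rho}+\frac{c_d}{\rho^2}\Big(\frac A\rho-\frac9{10}w\Big)\Big]\psi^2\Big\}\le\mathrm{Err}.$$

By (4.5) the left side is at least $c\Sigma$. Fix $\delta$ small, and then take $T_0$ small. We get $\Sigma\le C_\delta\mathfrak F$.

The term $O(\varepsilon^2)\psi$ in (4.1) contributes at most $C\sup k^{-4}\,\Sigma=o(1)\Sigma$ to $\mathfrak F$, and is absorbed. So we may replace $F$ by the left side of (4.1).

Together with (4.6), this bounds $\psi/\rho$, $\psi_\rho$ and $\mathcal D\psi$, hence $\varphi$ and $\nabla\varphi$, in weighted $L^2$ norms. The change of variables costs only powers of $T$. Since $\lambda(s)\le s$ and $s=\kappa\log\frac1T+O(1)$, the ratio of $w$ to $\exp(-\delta\Lambda(\kappa\log\frac1T))$ also lies between two powers of $T$. The proposition follows. ∎

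## 5. The exact solution

The weight $\omega$ is $O(T^\infty)$, and $T^{-j}\omega$ is increasing near $0$ for each $j$. Let $X^k_j$ be the space of radial distributions on $(0,T_0)\times\mathbb R^d$ with finite norm

$$\|F\|_{X^k_j}=\|T^j\omega^{-1}F\|_{L^2_TH^k_x}.$$

All constants below are independent of small $T_0$. The Duhamel operator

$$EF(T)=\int_0^T\frac{\sin((T-T')|\nabla|)}{|\nabla|}F(T')\,dT'$$

satisfies

$$\|EF(T)\|_{H^{k+1}}+\|\partial_TEF(T)\|_{H^k}\le C_jT^{-j}\omega(T)\|F\|_{X^k_j}.\tag{5.1}$$

Fix $1<R_0<R'<R_1$. Let $\chi=\chi(x/T)$ be a smooth radial cutoff, supported in $|y|<R_1$ and equal to $1$ on $|y|\le R'$.

**Lemma 5.1.** *For small $T_0$ there are linear maps $F\mapsto(\Psi,\tilde H_0,\tilde H_1)$, defined on $X^{-1}_0$, such that*

$$\Psi=E(F-\chi Q\Psi+\tilde H_1)+\partial_TE\tilde H_0.\tag{5.2}$$

*The functions $\tilde H_i$ vanish near $\{r\le R_0T\}$. For every $k\ge0$ there is $j_k$ such that*

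$$\|\tilde H_i\|_{X^k_{j_k}}\le C_k\|F\|_{X^{-1}_0},\qquad\|\Psi(T)\|_{H^k}\le C_kT^{-j_k}\omega(T)\|F\|_{X^k_0}.$$

*Proof.* By Proposition 4.1, the functional $(\Box+Q)\varphi\mapsto\langle F,\varphi\rangle$ is well defined and bounded for the norm $\|T^{-n_0}\omega\,\cdot\,\|_{L^2}$. The Riesz representation theorem gives a radial $\psi\in X^0_{n_0}$, linear and bounded in $F$, with $(\Box+Q)\psi=F$ in $\mathcal C$. Then, on all of $(0,T_0)\times\mathbb R^d$,

$$(\Box+\chi Q)(\chi\psi)=F+\partial_TH_0+H_1,$$

$$H_0=2\chi_T\psi,\qquad H_1=(\chi-1)(F+\chi Q\psi)-2\operatorname{div}(\psi\nabla\chi)-(\Box\chi)\psi.$$

For a fixed $n_1$ we have $H_0\in X^0_{n_1}$ and $H_1\in X^{-1}_{n_1}$. Both vanish for $r<R'T$.

These exterior sources may be rough, so we smooth them. Let $S$ be convolution in $x$ with a radial mollifier of radius $T^L$, where $L\geq2$. Then

$$\|(1-S)u\|_{H^{k-1}}\le CT^L\|u\|_{H^k}.$$

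By (5.1),

$$\psi^\sharp:=\partial_TE(1-S)H_0+E(1-S)H_1\in X^{-1}_{n_1-L},$$

and

$$(\Box+\chi Q)(\chi\psi-\psi^\sharp)=F-\chi Q\psi^\sharp+\partial_T(SH_0)+SH_1.$$

Multiplication by $\chi Q$ on $H^{-1}$ costs a fixed power of $1/T$. Fix $L$ so large that the operator $\mathcal K:F\mapsto\chi Q\psi^\sharp$ has norm $O(T_0)$ on $X^{-1}_0$.

Now apply the construction to $(1-\mathcal K)^{-1}F$ in place of $F$, and set $\Psi=\chi\psi-\psi^\sharp$ and $\tilde H_i=SH_i$. Then

$$(\Box+\chi Q)\Psi=F+\partial_T\tilde H_0+\tilde H_1.$$

The functions $\tilde H_i$ have the stated support and bounds. The two sides of (5.2) differ by a free wave that vanishes to infinite order at $T=0$, so they agree.

Finally, start from the bound for $\Psi$ in some $X^{-1}_j$. Each application of (5.1) to (5.2) gains one derivative and loses a fixed power of $T$. This gives the last estimate. ∎

**Proof of Proposition 3.1.** Write $\Psi=\mathcal GF$ for the map in Lemma 5.1. We solve

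$$\Psi=-\mathcal G\big[\chi\,\mathrm{Res}+\chi\,\mathcal N(\Psi)\big],\qquad\mathcal N(\Psi)=f(x,v_{\rm a}+\Psi)-f(x,v_{\rm a})-Q\Psi.\tag{5.3}$$

By (3.7), $\chi\,\mathrm{Res}$ is bounded in $X^d_0$. For functions of $H^d$ norm at most $1$, the standard composition estimate gives

$$\|\chi(\mathcal N(\Psi_1)-\mathcal N(\Psi_2))\|_{H^d}\le CT^{-C}\big(\|\Psi_1\|_{H^d}+\|\Psi_2\|_{H^d}\big)\|\Psi_1-\Psi_2\|_{H^d}.$$

Consider the unit ball for the norm $\sup_T\omega^{-3/4}\|\Psi(T)\|_{H^d}$. On this ball the bracket in (5.3) is bounded and Lipschitz with values in $X^d_0$, because $T^{-C}\omega^{1/2}$ is bounded. The norm of $\mathcal G$ from $X_0^d$ into this space is at most $C\sup_{T<T_0}T^{-j_d}\omega^{1/4}$, which tends to zero with $T_0$. So (5.3) is a contraction for small $T_0$.

The fixed point is $O(T^\infty)$ in $H^d$. If it is $O(T^\infty)$ in $H^k$, $k\ge d$, then so is the bracket in (5.3), and (5.2) gives the same bound in $H^{k+1}$. Thus $\Psi=O(T^\infty)$ in every $H^k$.

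Near $\{r\le R_0T\}$ we have $\chi=1$ and $\tilde H_i=0$, so $v=v_{\rm a}+\Psi$ solves (3.1) there. Formula (5.2) and the equation give smoothness in $T$ in that region. All bounds are uniform in $\eta$. Replacing $T_0$ by $T_0/2$ completes the proof. ∎

## 6. Proofs of Theorems 1 and 2

Let $v$ be given by Proposition 3.1. On the axis,

$$v(T,0)=\kappa^\alpha T^{-\alpha\beta}\big(\Phi(T^{-\kappa})+o(1)\big),\tag{6.1}$$

which is unbounded as $T\to0$. Let $\chi_0(x)$ be a smooth radial cutoff, equal to $1$ for $r\le T_0$ and supported in $r<R_0T_0$.

**Proof of Theorem 2.** Solve (1.3) with data $\chi_0\,(v,-v_T)|_{T=T_0}$. By finite speed of propagation, the solution equals $v(T_0-t,x)$ in $\{r\le T_0-t\}$ for as long as it exists. By (6.1) it cannot remain smooth up to $t=T_0$. ∎

**Proof of Theorem 1.** Put

$$h_5(u)=\frac{\sin2u-2u}{u^3},\qquad h_6(u)=\frac{(u-\sin u\cos u)(1-\cos2u)}{u^5}.$$

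These functions are even and entire, and $h_6(0)=\frac43$. As in [GNR], $W=u/r$ turns (1.1) into

$$W_{tt}-\Delta_{\mathbb R^5}W+h_5(rW)W^3+h_6(rW)W^5=0.$$

For $0<\eta\le1$ substitute

$$W(t,x)=(\tfrac34)^{1/4}\eta^{-1/2}\,v(T_0-t/\eta,\ x/\eta).$$

This gives (3.1) with a nonlinearity of the form (3.2), where $k_1,k_2$ are independent of $\eta$. Theorem 3 and Proposition 3.1 therefore provide a solution $W_\eta$ in a neighborhood of the cone $\{r\le t_*-t,\ 0\le t<t_*\}$, where $t_*=\eta T_0$.

With $\chi_\eta=\chi_0(\cdot/\eta)$, define

$$(\tilde u_0,\tilde u_1)=(1-\chi_\eta)(u_0,u_1)+\chi_\eta\,r\,(W_\eta,\partial_tW_\eta)|_{t=0}.$$

These data are admissible and equal $(u_0,u_1)$ for $r\ge R_0t_*$. The bounds in Proposition 3.1 are uniform in $\eta$, so scaling gives

$$\|r^{-1}(\tilde u_0-u_0,\tilde u_1-u_1)\|_{H^s\times H^{s-1}(\mathbb R^5)}\le C\eta^{2-s}.$$

If $u_0=u_1=0$, the energy is $O(\eta^2)$. Choose $\eta$ so small that $C\eta^{2-s}<\epsilon$ and $R_0t_*<\epsilon$.

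The solution $u$ with these data equals $rW_\eta$ in $\{r\le t_*-t\}$ for as long as it exists. Outside this cone, energy conservation and the Cauchy–Schwarz inequality give

$$|u(t,r)-u(t,t_*-t)|\le C(t_*-t)^{-1/2}.$$

So $u/r$ cannot become unbounded before $t_*$. By the standard continuation criterion for semilinear wave equations, $u$ is smooth on $[0,t_*)$. Since $u_r(t,0)=W_\eta(t,0)$, the stated asymptotics follow from (6.1). ∎
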